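\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\QED}{\textrm{Q.E.D.}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\lead}[1]{\medskip\noindent\textit{#1}}

\begin{document}

\title{SYMMETRY OF THE GROUND STATE\\ OF THE PLANAR SKYRME MODEL}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
In the planar Skyrme model a particle is described by a map $u:\RR^2\to\Sph$
of least energy among the maps of degree one. This map has long been assumed
to be a hedgehog. We prove that it is, and that it is unique up to the
symmetries of the model, for all coupling constants and for every potential
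$V(1-u_3)$ with $V(t)/t^4$ nonincreasing. The isoperimetric inequality for the
level sets of $u_3$ gives a lower bound on the energy, and a local form of the
virial theorem shows that this bound is sharp. The same estimate shows that
the ground states of the easy-axis ferromagnet with prescribed magnetization
are rotationally symmetric in every nonzero degree.
\end{abstract}

\section{INTRODUCTION}

When Skyrme proposed to describe the nucleon as a topological
soliton~\cite{skyrme}, he looked for it among the fields of maximal symmetry,
now called hedgehogs. Much of what has since been computed about a single
soliton rests on the conjecture that nothing is lost by this restriction, that
is, that a hedgehog has the least energy among \emph{all} fields of degree
one; see~\cite{MS}. The same conjecture underlies the planar, or ``baby,''
Skyrme model~\cite{LPZ,PSZ}, whose fields are maps $u:\RR^2\to\Sph$. Here it
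is supported by numerical work on the standard potential $1-u_3$ \cite{PSZ},
on the two-vacuum potential $1-u_3^2$ \cite{weidig}, and on the powers
$(1-u_3)^\alpha$, $0<\alpha\le4$ \cite{HK}. For $\alpha=2$, Lin and
Yang~\cite{LY} proved that a minimizer of degree one exists for a range of
couplings, and Li and Zhu~\cite{LZ} removed the restriction on the couplings.
These compactness arguments do not determine the shape of the minimizer. To
the best of my knowledge, among the potentials just listed it has been
identified only for $\alpha=4$, where an explicit conformal map saturates a
bound of Bogomolny type~\cite{LPZ,IRPZ,IW}.

In this paper we prove the hedgehog conjecture for the planar model, for all
of these potentials and all couplings. We show that there is a hedgehog whose
energy is less than that of every other topologically nontrivial field, apart
from its own images under the symmetries of the model. The potential $V(1-u_3)$
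need only be continuous and positive between the poles, with $V(0)=0$ and
$V(t)/t^4$ nonincreasing. The last condition is essential to the proof, and
the powers $\alpha>4$ are not covered. Nor do we claim anything about Skyrme's
three-dimensional model. As for higher degrees, numerical minimizers for the
standard potential are not rotationally symmetric from degree three
on~\cite{PSZ}.

Our main estimate also applies to a different problem. A planar
ferromagnet with an easy axis carries precessing solitons of every
degree~\cite{KIK}. Gustafson and Shatah~\cite{GSh} constructed such solitons
within the class of equivariant fields and proved their stability against
equivariant perturbations. We show that the underlying variational problem
needs no symmetry constraint: in each nonzero degree, and for each value of the
magnetization, minimizers exist and all of them are equivariant.

The obstacle in both problems is the winding of the field. Symmetrizing $u_3$
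shortens its level curves, which lowers the energy stored across these curves.
But the azimuthal angle of $u$ must still wind along them, and this costs more
on a shorter curve. The two effects can cancel exactly: the rational maps of a
given degree all have the same Dirichlet energy, whether they are symmetric or
not~\cite{BP}.

Our strategy is taken from Kiessling's proof of the cylindrical symmetry of
charged-particle beams~\cite{K}, which builds on~\cite{bandle,lions,CK}. There
the isoperimetric inequality is integrated over the level sets of a solution,
and the virial theorem forces equality. We use the same two ingredients, with
one change. The level set estimate bounds the energy from below by a
functional of the areas of the level sets, and we apply the virial theorem to
the minimizer of this functional. It shows that the energy across the level
curves dominates the energy along them at every level. This is exactly the
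condition under which the isoperimetric bound is attained.

Three further ideas come from elsewhere. The estimate of a phase gradient on
level curves by its circulation, in combination with the isoperimetric
inequality, is due to Erd\H{o}s~\cite{erdos}, who used it for the magnetic
Faber--Krahn inequality. An inequality between radial and angular derivatives,
analogous to ours, governs the linear stability of magnetic vortices in the
work of Gustafson and Sigal~\cite{GSi}. The logarithmic substitution which
makes our one-dimensional problem convex is that of geometric
programming~\cite{DPZ}.

Questions of the same kind have been studied for other planar solitons. For
Ginzburg--Landau vortices of degree one see~\cite{miro} in the plane and
\cite{CLWY,IN} in the disk; the method of~\cite{CK} was applied to curl-free
vortices in~\cite{CKgl}. Uniqueness and symmetry of magnetic skyrmions, which
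arise in micromagnetics and have a different energy, are the subject of the
recent paper~\cite{DMSS}. None of these results is used here.

Section 2 introduces the two models. The main theorems are stated in section 3
and proved in section 4.

\section{THE PLANAR MODELS}

For a map $u=(u_1,u_2,u_3):\RR^2\to\Sph\subset\RR^3$ we put $z=1-u_3\in[0,2]$
and
\begin{equation}\label{dist}
\mu_u(t)=\frac1{2\pi}\,\bigl|\{z>t\}\bigr|,\qquad 0<t<2 .
\end{equation}
We call $u$ a \emph{field} if $u\in H^1_{\rm loc}$, $\nabla u\in L^2(\RR^2)$,
and $\mu_u(t)<\infty$ for all $t\in(0,2)$. The last condition is a weak way of
saying that $u$ tends to the north pole at infinity. The topological density
and the degree of a field are
\begin{equation}
J=-\,u\cdot(\partial_1u\times\partial_2u),\qquad q=\frac1{4\pi}\int_{\RR^2}J\dd x .
\end{equation}
The degree is an integer; see Proposition 4.2. The reflection
$u_2\mapsto-u_2$ reverses its sign and preserves all other quantities
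considered below, so it suffices to treat $q\ge1$.

Let $(r,\vartheta)$ be polar coordinates about a point $x_0$, and let
$\chi\in\RR$. A field of the form
\begin{equation}\label{equi}
u_1+iu_2=e^{i(q\vartheta+\chi)}\sin\Theta(r),\qquad u_3=\cos\Theta(r),
\end{equation}
with $\Theta(0)=\pi$ and $\Theta(\infty)=0$, has degree $q$. It is called
\emph{equivariant}, and for $q=1$ a \emph{hedgehog}.

\subsection{The Skyrme model}

With a coupling constant $\kappa>0$, the static energy is
\begin{equation}\label{energy}
E(u)=\int_{\RR^2}\Bigl(\frac12|\nabla u|^2+\frac\kappa2J^2+V(z)\Bigr)\dd x .
\end{equation}
Throughout we assume that
\begin{equation}\label{V}
\begin{gathered}
V\in C([0,2]),\qquad V(0)=0,\qquad V>0\ \text{ on }(0,2),\\
t\mapsto V(t)/t^4\ \text{ is nonincreasing on }(0,2].
\end{gathered}
\end{equation}
This holds for $V(t)=\lambda\,t^\alpha(2-t)^\beta$ with $\lambda>0$,
$0<\alpha\le4$, $\beta\ge0$, and for sums of such terms. If $V(2)>0$, then the
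finiteness of $\mu_u$ follows from that of $E(u)$. If $V(2)=0$, it selects the
north pole as the vacuum. The energy is invariant under translations of the
plane and under rotations of $\Sph$ about the polar axis, which change $x_0$
and $\chi$ in \eqref{equi}.

\subsection{The easy-axis ferromagnet}

The Landau--Lifshitz equation $\partial_\tau u=u\times(\Delta u+u_3e_3)$
formally conserves the degree, the energy, and the magnetization, the last two
being
\begin{equation}
H(u)=\frac12\int_{\RR^2}\bigl(|\nabla u|^2+1-u_3^2\bigr)\dd x,\qquad
N(u)=\frac1{2\pi}\int_{\RR^2}z\dd x .
\end{equation}
Critical points of $H$ at fixed $N$ give solutions which precess uniformly
about the polar axis~\cite{KIK,GSh}.

\section{MAIN RESULTS}

We first introduce the one-dimensional problem which determines the hedgehog.
Put $\sigma(t)=t(2-t)$, and for $q\ge1$ and $k>0$ let
\begin{equation}\label{psi}
\psi_q(k)=\min_{A\ge k}\ \frac12\Bigl(A+\frac{q^2}A\Bigr)
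=\begin{cases}q,&k\le q,\\ \frac12(k+q^2/k),&k\ge q.\end{cases}
\end{equation}
For measurable $\nu:(0,2)\to(0,\infty)$ define
\begin{equation}\label{R}
\cR(\nu)=\int_0^2\Bigl(\psi_1(k)+\frac\kappa{2\nu}+V\nu\Bigr)\dd t,
\qquad k=\frac{2\mu}{\sigma\nu},\qquad\mu(t)=\int_t^2\nu\dd s .
\end{equation}
Here $\psi_1(\infty)=\infty$, so that $\mu$ is finite on $(0,2)$ whenever
$\cR(\nu)$ is finite. We write $y_+=\max(y,0)$.

\head{Theorem 3.1:} (Virial identity.) \textit{Assume \eqref{V}. Then $\cR$
has a minimizer $\nu_*$, unique up to null sets, and $\cR(\nu_*)<\infty$. The
minimizer is continuous on $(0,2)$, and together with the associated functions
$\mu_*$ and $k_*$ it satisfies
\begin{equation}\label{virial}
\frac{(k_*-1/k_*)_+}{2\nu_*}+\frac\kappa{2\nu_*^2}-V
=T,\qquad T(t):=\int_0^t\frac{(k_*-1/k_*)_+}{2\mu_*}\dd s .
\end{equation}
Moreover, $k_*\ge1$ on $(0,2)$.}

\medskip
Define $\Theta_*:[0,\infty)\to[0,\pi]$ by $\Theta_*(0)=\pi$, by
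\begin{equation}
\mu_*\bigl(1-\cos\Theta_*(r)\bigr)=r^2/2\qquad\text{for }0<r^2/2<\mu_*(0+),
\end{equation}
and by $\Theta_*(r)=0$ for larger $r$, if there are any. This function is
continuous, and strictly decreasing as long as it is positive.

\head{Theorem 3.2:} (Hedgehog symmetry.) \textit{Assume \eqref{V}. Every field
$u$ of degree $q\ge1$ satisfies
\begin{equation}\label{main}
E(u)\ge2\pi\cR(\nu_*).
\end{equation}
Equality holds if and only if $q=1$ and $u$ is the hedgehog \eqref{equi} with
$\Theta=\Theta_*$, for some $x_0\in\RR^2$ and $\chi\in\RR$.}

\medskip
For the ferromagnet there is no restriction on the degree.

\head{Theorem 3.3:} (Symmetry of precessing solitons.) \textit{Let $q\ge1$ be
an integer and $N>0$. Then $H$ attains its minimum among all fields of degree
$q$ with $N(u)=N$. Every minimizer is equivariant about some point, with
$\Theta$ nonincreasing.}

\section{PROOFS}

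We describe a field by the areas of the level sets of $z$. In this
representation we prove an isoperimetric estimate and determine its cases of
equality. We then prove Theorem 3.1, and deduce the two symmetry theorems.

\subsection{The level set representation}

Let $\mu$ be a positive nonincreasing function on $(0,2)$ whose pointwise
derivative satisfies $\nu:=-\mu'>0$ a.e. We set
\begin{equation}\label{D}
k=\frac{2\mu}{\sigma\nu},\qquad \cD_q(\mu)=\int_0^2\psi_q(k)\dd t .
\end{equation}
We call $\mu$ a \emph{$q$-taut profile} if, in addition, it is locally
absolutely continuous and $k\ge q$ a.e. In this case
$\nu\le2\mu/(q\sigma)$, so $\mu$ is locally Lipschitz.

A $q$-taut profile defines a map $u[\mu]$ of the form \eqref{equi}, as follows.
Let $r_-=\sqrt{2\mu(2-)}$ and $r_+=\sqrt{2\mu(0+)}\le\infty$. We put
$\Theta=\pi$ for $r\le r_-$ and $\Theta=0$ for $r\ge r_+$, and in between we
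define $\Theta$ by $\mu(1-\cos\Theta)=r^2/2$.

\head{Lemma 4.1:} \textit{Let $\mu$ be a $q$-taut profile with
$\cD_q(\mu)<\infty$. Then $u=u[\mu]$ is a field of degree $q$ with $\mu_u=\mu$,
and}
\begin{equation}\label{radial}
\frac12\int|\nabla u|^2\dd x=2\pi\cD_q(\mu),\qquad
\int J^2\dd x=2\pi q^2\int_0^2\frac{\dd t}\nu .
\end{equation}

\lead{Proof:} The function $t\mapsto r=\sqrt{2\mu(t)}$ is locally absolutely
continuous with negative derivative a.e. Hence its inverse is locally
absolutely continuous on $(r_-,r_+)$, and we may substitute
$r\dd r=-\nu\dd t$. Since $\sin^2\Theta=\sigma$, we find a.e.\ on
$(r_-,r_+)$
\begin{equation}\label{kmeaning}
k=-\frac{r\,\Theta'}{\sin\Theta},\qquad
|\nabla u|^2=\Theta'^2+\frac{q^2\sin^2\Theta}{r^2}=\frac1\nu\Bigl(k+\frac{q^2}k\Bigr),
\qquad J=\frac q\nu .
\end{equation}
Integration gives \eqref{radial} and $\int J\dd x=4\pi q$. The map $u$ is
continuous, and it is constant on each of the sets $r\le r_-$ and $r\ge r_+$,
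so it belongs to $H^1_{\rm loc}$. Clearly $\mu_u=\mu$. \QED

\head{Proposition 4.2:} \textit{The degree $q$ of a field is an integer, and
for every bounded Borel function $h$ on $[0,2]$,}
\begin{equation}\label{degree}
\int_{\RR^2}h(z)\,J\dd x=2\pi q\int_0^2h(t)\dd t .
\end{equation}

\lead{Proof:} By stereographic projection, $u$ defines an element of
$H^1(\Sph;\Sph)$, and smooth maps are dense in this space~\cite{SU}. For smooth
maps and continuous $h$, \eqref{degree} is the usual degree formula, since the
area form of $\Sph$ projects to $2\pi\dd t$ on the axis. Both sides pass to the
limit in $H^1$. Thus the image of the finite measure $J\dd x$ under $z$ is
$2\pi q\dd t$, which gives \eqref{degree} for Borel $h$. \QED

\medskip
Now let $u$ be any field, and let $\Omega=\{0<z<2\}$. Outside $\Omega$ we have
$\nabla u=0$ a.e. On $\Omega$ we introduce the vector fields
\begin{equation}
a=\frac{\nabla z}{\sqrt{\sigma(z)}},\qquad
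b=\frac{u_1\nabla u_2-u_2\nabla u_1}{\sqrt{\sigma(z)}} .
\end{equation}
They are the components of $\nabla u$ along the meridians and the parallels
of $\Sph$. With $a^\perp=(a_2,-a_1)$ we therefore have, a.e.\ in $\Omega$,
\begin{equation}\label{split}
|\nabla u|^2=|a|^2+|b|^2,\qquad J=b\cdot a^\perp .
\end{equation}

If $f$ is integrable on $\{t<z<2\}$ for every $t>0$, we write
\begin{equation}
\av f(t)=-\frac1{2\pi}\,\frac{\mathrm d}{\mathrm dt}\int_{\{t<z<2\}}f\dd x .
\end{equation}
This derivative exists a.e., and $2\pi\av f$ is the density of the absolutely
continuous part of the image of $f\dd x$ under $z$. Consequently, for $f\ge0$
and Borel $h\ge0$,
\begin{equation}\label{push}
\int_\Omega h(z)f\dd x\ge2\pi\int_0^2h\,\av f\dd t .
\end{equation}
If $\mu_u$ is locally absolutely continuous, then preimages of null subsets
of $(0,2)$ are null, and \eqref{push} is an equality. The Cauchy--Schwarz
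inequality on the sets $\{t<z\le t+\epsilon\}$ gives, as $\epsilon\to0$,
\begin{equation}\label{CS}
\av{fg}^2\le\av{f^2}\,\av{g^2}\qquad\text{a.e.}
\end{equation}

\subsection{Isoperimetric estimates}

Let $P(t)$ be the perimeter of $\{z>t\}$ in the sense of De Giorgi. We use two
classical facts; see~\cite{maggi}. The first is the co-area formula, which
gives $2\pi\av{|\nabla z|}=P$ a.e. The second is the isoperimetric inequality:
a planar set of finite positive area $S$ has perimeter at least
$\sqrt{4\pi S}$, with equality only if it is a disk up to a null set.

\head{Lemma 4.3:} \textit{Let $u$ be a field of degree $q\ge1$, and let
$\mu=\mu_u$. Then $\mu>0$ on $(0,2)$, $\nu=-\mu'>0$ a.e., and}
\begin{gather}
\frac12\int|\nabla u|^2\dd x\ge2\pi\cD_q(\mu),\label{iso1}\\
\int J^2\dd x\ge2\pi q^2\int_0^2\frac{\dd t}\nu,\qquad
\int V(z)\dd x\ge2\pi\int_0^2V\nu\dd t .\label{iso2}
\end{gather}

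\lead{Proof:} By \eqref{degree}, $\int_{\{z>t\}}J\dd x=2\pi q(2-t)$. Hence
$\mu(t)>0$ and $\av J=q$. Also $\av1=\nu$. Put $A=\av{|a|^2}$ and
$B=\av{|b|^2}$, which are finite a.e. The isoperimetric inequality, the
co-area formula and \eqref{CS} give
\begin{equation}\label{chain}
8\pi^2\mu\le P^2=4\pi^2\av{|\nabla z|}^2\le4\pi^2\,\sigma\,\nu\,A\qquad\text{a.e.}
\end{equation}
Thus $\nu>0$ and $A\ge k$ a.e. Since $|J|\le|a||b|$, \eqref{CS} also gives
$AB\ge q^2$. By \eqref{split}, \eqref{push} and \eqref{psi},
\begin{equation}\label{chain2}
\frac12\int|\nabla u|^2\dd x\ge\pi\int_0^2(A+B)\dd t
\ge\pi\int_0^2\Bigl(A+\frac{q^2}A\Bigr)\dd t\ge2\pi\int_0^2\psi_q(k)\dd t .
\end{equation}
This is \eqref{iso1}. For the first inequality in \eqref{iso2} we may assume
$J\in L^2$. Then $q^2=\av J^2\le\nu\av{J^2}$, and we apply \eqref{push}. The
second is \eqref{push} with $f=1$ and $h=V$. \QED

\lead{Remark:} Where $k<q$, the minimum in \eqref{psi} is attained at $A=q$,
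and the isoperimetric inequality plays no role. By \eqref{kmeaning}, the
opposite case $k\ge q$ means that the radial derivative dominates the angular
one. In that case the estimate is rigid, as we show next.

\head{Lemma 4.4:} \textit{Let $u$ be a field of degree $q\ge1$ such that
$\mu=\mu_u$ is a $q$-taut profile. If equality holds in \eqref{iso1}, then
$u=u[\mu]$ for some $x_0$ and $\chi$.}

\lead{Proof:} We have $A\ge k\ge q$, and $A+q^2/A$ is strictly increasing for
$A\ge q$. So equality in \eqref{chain2} forces $A=k$ and $B=q^2/k$ a.e. Then
both ends of \eqref{chain} agree. Hence $P=2\pi\sqrt{2\mu}$, and for a.e.\ $t$
the set $\{z>t\}$ is a disk of radius $\sqrt{2\mu(t)}$, up to a null set.

Put $c=\sqrt{2\mu}/\nu$. Since \eqref{push} is now an equality, we can expand
squares and obtain
\begin{align}
\int_\Omega\bigl(|\nabla z|-c(z)\bigr)^2\dd x
&=\int_0^2\bigl(2\pi\sigma A-2cP+2\pi\nu c^2\bigr)\dd t=0,\label{sq1}\\
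\int_\Omega\Bigl|\,b-\frac q{k(z)}\,a^\perp\Bigr|^2\dd x
&=2\pi\int_0^2\Bigl(B-\frac{2q^2}k+\frac{q^2A}{k^2}\Bigr)\dd t=0.\label{sq2}
\end{align}
Each term is integrable: in \eqref{sq1} it is a multiple of $\sigma k$, and in
\eqref{sq2} a multiple of $q^2/k\le q$.

We show that the disks are concentric. Fix $0<t_1<t_2<2$, let
$\bar z=\max(t_1,\min(z,t_2))$, and put $w=\sqrt{2\mu(\bar z)}$. This is a
Lipschitz function of $z$. By the chain rule and \eqref{sq1},
$|\nabla w|\le1$ a.e., so we may take $w$ to be $1$-Lipschitz. Consider two of
our disks, $G$ and $G'$, which belong to levels in $(t_1,t_2)$ and have radii
$\rho<\rho'$. Up to null sets, $G=\{w<\rho\}$ and $G'=\{w<\rho'\}$. Thus
$w\le\rho$ on $G$, and therefore $w<\rho'$ on the open disk of radius $\rho'$
concentric with $G$. This disk is contained in $G'$ and has the same area, so
it is $G'$. As $t_1$ and $t_2$ are arbitrary, all the disks have a common
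center $x_0$. It follows that $u_3=\cos\Theta(|x-x_0|)$ a.e., with the
function $\Theta$ of $u[\mu]$.

Now $\Omega$ is the connected open set $r_-<r<r_+$, up to a null set. There
$a=\Theta'\nabla r$, so that $a^\perp=-r\Theta'\nabla\vartheta$. By \eqref{sq2}
and \eqref{kmeaning}, $b=q\sin\Theta\,\nabla\vartheta$. The function
$\zeta=e^{-iq\vartheta}(u_1+iu_2)/\sin\Theta$ lies in $H^1_{\rm loc}(\Omega)$
and satisfies
\[
|\zeta|=1,\qquad
\operatorname{Im}(\bar\zeta\,\nabla\zeta)=\frac b{\sin\Theta}-q\nabla\vartheta=0 .
\]
Hence $\zeta$ is a constant $e^{i\chi}$. \QED

\subsection{Convexity of the reduced problem}

\head{Lemma 4.5:} \textit{On the set where it is finite, $\cR$ is a strictly
convex functional of $\log\nu$. It has a minimizer, unique up to null sets.}

\lead{Proof:} Let $\nu=\nu_0^{1-s}\nu_1^s$ with $0<s<1$. H\"older's inequality
gives $\mu\le\mu_0^{1-s}\mu_1^s$, and hence $k\le k_0^{1-s}k_1^s$. The function
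$y\mapsto\psi_1(e^y)=\cosh(y_+)$ is convex and nondecreasing, so
\[
\psi_1(k)\le(1-s)\,\psi_1(k_0)+s\,\psi_1(k_1).
\]
The other two terms in \eqref{R} are strictly convex in $\log\nu$. This proves
the convexity, and with it the uniqueness.

For $\nu=t^{-1/2}$ we have $k=4/(\sqrt{2t}+t)$, so $\cR$ is not identically
infinite. Let $\nu_j$ be a minimizing sequence, and let $W=\min(V,1)$. Since
$y^2\le e^y+e^{-y}$, the functions $\log\nu_j$ are bounded in
$L^2(W\dd t)$. By Mazur's lemma, suitable convex combinations of the tails of a
subsequence converge in this space and a.e. By convexity they again form a
minimizing sequence. We may thus assume that $\nu_j\to\nu$ a.e., with
$0<\nu<\infty$. Fatou's lemma gives $\mu\le\liminf\mu_j$, hence
$\psi_1(k)\le\liminf\psi_1(k_j)$ a.e. A second application gives
$\cR(\nu)\le\liminf\cR(\nu_j)$. \QED

\subsection{Proof of the Virial Theorem}

In this subsection $\nu$ is the minimizer given by Lemma 4.5, and we omit the
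stars. We put $\Gamma=k\,\psi_1'(k)=\frac12(k-1/k)_+$.

\head{Proposition 4.6:} \textit{After a change on a null set, $\nu$ is
continuous on $(0,2)$, and \eqref{virial} holds.}

\lead{Proof:} Let $\eta$ be measurable with $|\eta|\le1$, and let
$\nu_\epsilon=\nu(1+\epsilon\eta)$ with $|\epsilon|\le\frac12$. This variation
dilates each layer between two level curves by its own factor. We have
\[
k_\epsilon=k\,\frac{1+\epsilon\bar\eta}{1+\epsilon\eta},\qquad
\bar\eta(t)=\frac1{\mu(t)}\int_t^2\nu\eta\dd s,\qquad|\bar\eta|\le1 .
\]
The function $\psi_1$ is $C^1$ with $0\le\psi_1'\le\frac12$, and
$k\le2\psi_1(k)$ is integrable. So we may differentiate under the integral sign
at $\epsilon=0$, and find
\[
0=\int_0^2\Bigl(\Gamma\,(\bar\eta-\eta)+\Bigl(V\nu-\frac\kappa{2\nu}\Bigr)\eta\Bigr)\dd t .
\]
The function $T(t)=\int_0^t\Gamma/\mu\dd s$ is finite and continuous on
$[0,2)$, because $\Gamma$ is integrable and $\mu\ge\mu(t)>0$ on $(0,t)$. By
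Fubini's theorem $\int\Gamma\bar\eta\dd t=\int T\nu\eta\dd t$. Since $\eta$ is
arbitrary,
\[
(T+V)\,\nu=\Gamma+\frac\kappa{2\nu}\qquad\text{a.e.},
\]
which is \eqref{virial}. Inserting $k=2\mu/(\sigma\nu)$ and solving for $\nu$
gives
\[
\frac1{\nu^2}=\min\Bigl\{\frac{2(T+V)}\kappa,\
\frac{T+V+\sigma/(4\mu)}{\kappa/2+\mu/\sigma}\Bigr\}.
\]
The right-hand side is continuous and positive on $(0,2)$. \QED

\lead{Remark:} Integrating \eqref{virial} against $\nu\dd t$ gives
$\int\kappa/(2\nu)\dd t=\int V\nu\dd t$. This is the usual virial theorem, the
equality of the Skyrme and potential energies. The function $T$ is the radial
stress of the hedgehog, and \eqref{virial} shows that it is nonnegative. This
sign is what we use next.

\head{Lemma 4.7:} \textit{We have $k\ge1$ on $(0,2)$.}

\lead{Proof:} Suppose that $k(t_0)<1$. Let $[t_0,t_1)$, with $t_1\le2$, be the
largest interval starting at $t_0$ on which $k<1$. On this interval
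$\Gamma=0$, so $T$ equals a constant $T_0\ge0$, and \eqref{virial} becomes
\[
\frac\kappa{2\,(t^2\nu)^2}=\frac{T_0}{t^4}+\frac{V(t)}{t^4}.
\]
By \eqref{V} the right-hand side is nonincreasing. Hence $t^2\nu$ is
nondecreasing on $[t_0,t_1)$.

The function $Y=t\mu/(2-t)$ satisfies
\[
k=\frac{2Y}{t^2\nu},\qquad
\frac{Y'}Y=\frac2\sigma-\frac\nu\mu=\frac2\sigma\Bigl(1-\frac1k\Bigr).
\]
So $Y$, and therefore $k$, decreases on $[t_0,t_1)$. As $k$ is continuous on
$(0,2)$, it follows that $t_1=2$. But then
\[
\mu(t_0)=\int_{t_0}^2\nu\dd t\ge t_0^2\,\nu(t_0)\int_{t_0}^2\frac{\dd t}{t^2}
=\frac12\,\sigma(t_0)\,\nu(t_0),
\]
that is, $k(t_0)\ge1$. This is a contradiction. \QED

\medskip
Lemma 4.5, Proposition 4.6 and Lemma 4.7 together prove Theorem 3.1.

\lead{Remark:} The exponent $4$ is the limit of the method. If $V=t^\alpha$
with $\alpha>4$, then for $\nu=\sqrt{\kappa/(2V)}$ the function $t^2\nu$ is
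strictly decreasing, and the last computation gives $k<1$ everywhere. This
$\nu$ minimizes the integrand of $\cR$ pointwise. The estimate of Lemma 4.3
then yields only the known bound
$E\ge4\pi+2\pi\int_0^2\sqrt{2\kappa V}\dd t$ of~\cite{IRPZ,IW}.

\subsection{Concluding the proofs of the Symmetry Theorems}

\lead{Proof of Theorem 3.2:} By Theorem 3.1, $\mu_*$ is a $1$-taut profile, and
$\mu_*(2-)=0$. By Lemma 4.1 the hedgehog $u[\mu_*]$, whose angle is
$\Theta_*$, is a field of degree one with $E=2\pi\cR(\nu_*)$.

Now let $u$ be any field of degree $q\ge1$ and finite energy. Let $\mu=\mu_u$,
with $\nu$ and $k$ as in \eqref{D}. Since $\mu$ is positive and nonincreasing,
$\hat\mu(t):=\int_t^2\nu\dd s\le\mu(t)$. Hence
$\hat k:=2\hat\mu/(\sigma\nu)\le k$. The function $\psi_q(k)$ is nondecreasing
in both $q$ and $k$, so Lemma 4.3 gives
\begin{align*}
\frac{E(u)}{2\pi}
&\ge\int_0^2\Bigl(\psi_q(k)+\frac{\kappa q^2}{2\nu}+V\nu\Bigr)\dd t\\
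&\ge\int_0^2\Bigl(\psi_1(\hat k)+\frac\kappa{2\nu}+V\nu\Bigr)\dd t
=\cR(\nu)\ge\cR(\nu_*).
\end{align*}
This proves \eqref{main}.

Suppose that equality holds. Then $q=1$, and $\nu=\nu_*$ by Lemma 4.5. Moreover
$\psi_1(k)=\psi_1(k_*)$ a.e., where $k\ge\hat k=k_*\ge1$. Since $\psi_1$ is
strictly increasing on $[1,\infty)$, we get $k=k_*$ a.e. Thus $\mu=\mu_*$ a.e.,
and in fact everywhere, because $\mu$ is monotone and $\mu_*$ is continuous.
Finally, equality must hold in \eqref{iso1}. By Lemma 4.4, $u=u[\mu_*]$ for
some $x_0$ and $\chi$. \QED

\medskip
We turn to the ferromagnet. Since $1-u_3^2=2z-z^2$, the layer cake formula and
\eqref{iso1} give, for a field $u$ of degree $q\ge1$ with $N(u)=N$ and
$\mu=\mu_u$,
\begin{equation}\label{F}
\int_0^2\mu\dd t=N,\qquad\frac{H(u)}{2\pi}\ge N+\cF(\mu),\qquad
\cF(\mu):=\cD_q(\mu)-\int_0^2t\,\mu\dd t .
\end{equation}
By Lemma 4.1, equality holds for $u=u[\mu]$ if $\mu$ is $q$-taut. For this
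energy the passage to a taut profile can be made explicitly.

\head{Lemma 4.8:} \textit{For $u$ and $\mu$ as in \eqref{F} there is a $q$-taut
profile $\tilde\mu$ with $\int_0^2\tilde\mu\dd t=N$ and
$\cF(\tilde\mu)\le\cF(\mu)$. The inequality is strict unless
$\tilde\mu=\mu$.}

\lead{Proof:} Let $\tilde k=\max(k,q)$, and with a constant $C>0$ put
\[
\tilde\mu(t)=C\exp\Bigl(-\int_1^t\frac{2\dd s}{\sigma\tilde k}\Bigr).
\]
This is a $q$-taut profile whose function \eqref{D} is $\tilde k$, so
$\cD_q(\tilde\mu)=\cD_q(\mu)$. The function $\log\mu$ is nonincreasing, with
derivative $-2/(\sigma k)\le-2/(\sigma\tilde k)$ a.e. Therefore
$\tilde\mu/\mu$ is nondecreasing. In particular $\tilde\mu$ is integrable on
$(0,1)$, and it is bounded on $(1,2)$, so we can choose $C$ such that
$\int\tilde\mu\dd t=N$. There is a $t_0\in[0,2]$ with
$(t-t_0)(\tilde\mu-\mu)\ge0$ on $(0,2)$. Hence
\[
\cF(\mu)-\cF(\tilde\mu)=\int_0^2(t-t_0)(\tilde\mu-\mu)\dd t\ge0 .
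\]
Equality forces $\tilde\mu=\mu$ a.e., and then everywhere, by monotonicity and
continuity. \QED

\lead{Proof of Theorem 3.3:} Let $F_*$ be the infimum of $\cF$ over the
$q$-taut profiles with integral $N$. By \eqref{F} and Lemmas 4.1 and 4.8, the
infimum of $H$ is $2\pi(N+F_*)$. If $u$ is a minimizer, then $\mu_u$ is
$q$-taut by Lemma 4.8, and equality holds in \eqref{iso1}. So $u=u[\mu_u]$ by
Lemma 4.4. It remains to show that $F_*$ is attained.

Clearly $F_*\ge2q-2N$. For $0<s<1$ with $s\le1/q$, the profile
$\mu=C\,((2-t)/t)^s$ with integral $N$ has $k=1/s$ and
$\int t\mu\dd t=(1-s)N$. Thus
\[
\cF(\mu)=2q+\frac{(1-qs)^2}s-(1-s)N .
\]
Taking $s=1/q$ if $q\ge2$, and $s$ close to $1$ if $q=1$, we see that
$F_*<2q$.

Let $\mu_j$ be a minimizing sequence. Since $\cD_q\ge2q$, we have
$\liminf\int t\mu_j\dd t>0$. Also
\[
t\,\mu_j(t)\le N,\qquad|(\log\mu_j)'|\le\frac2{q\sigma}.
\]
If $\mu_j(1)\to0$ along a subsequence, then $\mu_j\to0$ pointwise, and
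$\int t\mu_j\dd t\to0$ by bounded convergence, which is impossible. So, along a
subsequence, $\log\mu_j$ converges locally uniformly to a function $\log\mu$,
and $\int t\mu_j\dd t\to\int t\mu\dd t$. The functions
$\eta_j=1/k_j=-\frac\sigma2(\log\mu_j)'$ take values in $[0,1/q]$ and converge
weakly in $L^2(0,2)$ to $\eta=-\frac\sigma2(\log\mu)'$. By convexity and
Fatou's lemma,
\[
\frac12\int_0^2\Bigl(\frac1\eta+q^2\eta\Bigr)\dd t\le\liminf\cD_q(\mu_j)<\infty .
\]
Hence $0<\eta\le1/q$ a.e. So $\mu$ is a $q$-taut profile with
$\cF(\mu)\le F_*$ and $0<\int\mu\dd t\le N$. Multiplying $\mu$ by the constant
$N/\!\int\mu\dd t\ge1$ leaves $k$ unchanged and does not increase $\cF$. The
resulting profile attains $F_*$. \QED

\end{document}
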